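\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\EG}{\underline{\rm E}\Gamma}
\newcommand{\spin}{\Omega^{\rm spin}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}

\begin{document}

\title[On positive scalar curvature for arithmetic and finite groups]{On positive scalar curvature\\ for arithmetic and finite fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gromov--Lawson--Rosenberg conjecture in all sufficiently large dimensions for every finite group of odd order and for every arithmetic group without $2$-torsion. For the other arithmetic groups, we obtain the same result away from the prime $2$. For the Bianchi groups, we prove the conjecture in full. The general results rest on a \emph{symmetrisation} of bordism classes: modulo a finite skeleton, the complex bordism of the classifying space is generated by manifolds with an action of $\SU$.
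\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed connected spin manifold of dimension $n\geq5$ with fundamental group~$\Gamma$. Its Dirac operator has an index $\alpha(M)$ in the $K$-theory $KO_n(C^*_r\Gamma)$ of the real reduced $C^*$-algebra. The \emph{Gromov--Lawson--Rosenberg conjecture} for $\Gamma$ predicts that $M$ carries a metric of positive scalar curvature if and only if $\alpha(M)=0$. It is one of the main reasons for computing equivariant $K$-homology. Rahm~\cite{Rahm} has computed the contribution of the finite subgroups to the equivariant $K$-homology of the Bianchi groups, and he recalls that the assembly map accounts for one direction of the conjecture, the vanishing of the obstructions. This paper is about the other direction, the existence of the metrics.

Existence is open even for finite groups. It is known for the trivial group~\cite{Stolz92}, for groups with periodic cohomology~\cite{KS,BGS} and for some further $2$-groups~\cite{Malhotra}. For groups of odd order and higher rank, the closest results are those of Botvinnik and Rosenberg~\cite{BR} on elementary abelian groups and of Hanke~\cite{Hanke} on non-spin manifolds with abelian fundamental group. Both exclude the so-called toral classes, and both use an explicit description of the group homology. We know of no earlier result for a non-abelian group of odd prime power order. For infinite groups, Hughes~\cite{Hughes} treats certain low-dimensional groups whose finite subgroups have odd order and periodic cohomology, while Schick~\cite{Schick} has found a $5$-dimensional counterexample with $\Gamma=\Z^4\times\Z/3$. The general theorems available are \emph{stable} ones~\cite{RS95,Stolz02}. They produce a metric on the product of $M$ with a power of a Bott manifold, not on $M$ itself.

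We show that, away from the prime $2$, no stabilisation is needed once $n$ exceeds a bound which depends only on $\Gamma$. No computation of the homology of $\Gamma$ is involved. As in~\cite{Rahm}, we work one prime at a time on the cells with non-trivial stabiliser, but the stabilisers may now be arbitrary finite groups.

\section{Statement of the results}

Let $\EG$ be the classifying space for proper actions. By the \emph{assembly map} we mean the real Baum--Connes map $KO^\Gamma_*(\EG)\to KO_*(C_r^*\Gamma)$. Write $ko^+_n(X)\subset ko_n(X)$ for the subgroup of connective real $K$-homology represented by spin manifolds of positive scalar curvature.

\begin{theorem}\label{main}
Let $\Gamma$ be a virtually torsion-free group with a cocompact model for $\EG$. There is an integer $n_0$ such that the following hold for every closed connected oriented manifold $M$ of dimension $n\geq n_0$ with fundamental group $\Gamma$.
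\begin{enumerate}
\item Suppose that the assembly map is injective, that $\Gamma$ has no $2$-torsion and that $M$ is spin. Then $M$ admits positive scalar curvature if and only if $\alpha(M)=0$.
\item Suppose that the assembly map is injective, that $M$ is spin and that $\alpha(M)=0$. Then $2^k[M]\in ko_n^+(B\Gamma)$ for some $k$.
\item Suppose that the universal cover of $M$ is not spin. If $\Gamma$ has no $2$-torsion, or if $M$ is stably complex, then $M$ admits positive scalar curvature.
\end{enumerate}
\end{theorem}

Arithmetic groups are virtually torsion-free, have cocompact models~\cite{Ji}, and have injective assembly maps~\cite{Kasparov}. Schick's example shows that the restriction on the dimension cannot be dropped. For finite groups, we obtain a conjecture of Rosenberg~\cite{Rosenberg} in all but finitely many dimensions.

\begin{corollary}\label{odd}
For every finite group $G$ of odd order, there is an integer $n_0$ such that a closed connected manifold of dimension at least $n_0$ with fundamental group $G$ admits positive scalar curvature if and only if its universal cover does.
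\end{corollary}

Our proof does not give a value for $n_0$. It leaves open the toral classes, which occur in low dimensions, and the $2$-primary part of the conjecture for general groups. For the Bianchi groups (PSL$_2$ of a ring of imaginary quadratic integers), a separate argument handles both the prime $2$ and the low dimensions.

\begin{theorem}\label{bianchi}
The Bianchi groups and their subgroups of finite index satisfy the Gromov--Lawson--Rosenberg conjecture in every dimension $n\geq5$.
\end{theorem}

Theorem~\ref{main} is deduced from the following statement on bordism, in which $Y_{hG}=EG\times_GY$.

\begin{theorem}\label{symmetry}
Let $G$ be a finite group, $Y$ a finite $G$-CW complex and $X=Y_{hG}$. There is a map $K\to X$ from a finite complex with the following properties.
\begin{enumerate}
\item The group $MU_*(X)$ is generated by the image of $MU_*(K)$ and by the classes of connected manifolds which admit a non-trivial smooth action of $\SU$.
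\item The same holds for $\spin_*(X)$ after inverting $2$. It holds integrally if all stabilisers of $Y$ have odd order.
\end{enumerate}
\end{theorem}

The maps from these manifolds to $X$ are not required to be invariant.

\subsubsection*{Organisation of the paper}
Sections~\ref{psc} and~\ref{bordism} collect the results which we quote. In Section~\ref{divisible}, we isolate the divisible part of the bordism of a Borel construction, and in Section~\ref{sym} we represent it by $\SU$-manifolds. Section~\ref{reduction} contains the proofs of Theorems~\ref{symmetry} and~\ref{main} and of Corollary~\ref{odd}. Theorem~\ref{bianchi} is proved in Section~\ref{Bianchi}.

\section{Recalls about positive scalar curvature and the assembly map}\label{psc}

Let $D\colon\spin_*(X)\to ko_*(X)$ be the Atiyah--Bott--Shapiro orientation. It is surjective for a point, so $ko_*^+(X)$ is a $ko_*$-submodule. The index $\alpha(M)$ is the image of $D[M]$ under
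\[
\alpha\colon ko_n(B\Gamma)\to KO_n(B\Gamma)\to KO_n^\Gamma(\EG)\to KO_n(C^*_r\Gamma),
\]
and this map vanishes on $ko_n^+(B\Gamma)$ by~\cite{Rosenberg}. Let $H_n^+(X)\subset H_n(X;\Z)$ be the subgroup represented by oriented manifolds of positive scalar curvature. We use three theorems.

\begin{itemize}
\item[(P1)] (Stolz and Jung; see~\cite{RS01,Fuehring}.) Let $M$ be closed and connected, of dimension $n\geq5$, with fundamental group $\Gamma$. If $M$ is spin, it admits positive scalar curvature if and only if $D[M]\in ko_n^+(B\Gamma)$. If $M$ is oriented and its universal cover is not spin, it admits positive scalar curvature if and only if $[M]\in H_n^+(B\Gamma)$.
\item[(P2)] (Stolz~\cite{Stolz02}; for finite groups~\cite{RS95}.) If the assembly map is injective and $\alpha(M)=0$, then $b^kD[M]\in ko_*^+(B\Gamma)$ for some $k$, where $b\in ko_8$ is the Bott class.
\item[(P3)] (Lawson and Yau~\cite{LY}.) A closed connected manifold with a non-trivial smooth action of $\SU$ admits positive scalar curvature.
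\end{itemize}

\section{Recalls about equivariant complex bordism}\label{bordism}

Fix a prime $p$ and a power $q$ of $p$. \emph{From here until the end of the proof of Proposition~\ref{core}, all bordism groups are localised at $p$.}

Let $T$ be a torus of dimension $r$, and $T[m]$ its $m$-torsion subgroup. For a closed subgroup $H$, let $H^\perp$ be the group of characters of $T$ which are trivial on $H$. A \emph{$q$-complex} is a $T$-space equivalent to a finite $T$-CW complex with all stabilisers in $T[q]$. Let $MU^T_*$ be tom Dieck's homotopical bordism, and put
\[
L=MU^T_*(\mathrm{pt}),\qquad h_*(F)=MU_*(F_{hT}),\qquad E=h_*(\mathrm{pt})=MU_*(BT).
\]
The ring $L$ acts on $h_*(F)$ through $L\to MU^*(BT)$. Since $h_n(F)\cong MU^T_{n+r}(F\times ET)$, there is a natural product
\[
MU^T_*(F)\otimes_LE\longrightarrow h_*(F),
\]
which is $MU^*(BT)$-linear in the second variable. A unitary representation $W$ has an Euler class $e(W)\in L$, and there is a Gysin sequence
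\[
h_*(F\times S(W))\to h_*(F)\xrightarrow{\,e(W)\,}h_*(F)\to h_*(F\times S(W)).
\]
We suppress degree shifts. The theory $MU^T_*$ has the same sequence. We need the following facts.

\begin{itemize}
\item[(B1)] For every closed $H\leq T$, the ring $MU^H_*$ is concentrated in even degrees~\cite{Comezana}. By the Gysin sequences, the Euler classes of linearly independent characters therefore form a regular sequence in $L$. The quotient is $MU^H_*$, where $H$ is their common kernel. In particular, $e(\chi\psi^{-1})\equiv e(\chi)$ modulo $e(\psi)$.
\item[(B2)] For $H$ finite, let $S_H=\{e(W)\mid W^H=0\}$ and $\Phi_H=S_H^{-1}MU^H_*$. This is the coefficient ring of the geometric fixed point spectrum $\Phi^HMU$. It is a polynomial ring over a Laurent polynomial ring over $MU_*$~\cite{tomDieck}.
\item[(B3)] The pair $(L,MU^T_*MU)$ is a flat Hopf algebroid, and $MU^T_*(-)$ takes values in its graded comodules~\cite{CGK,HM}. Each $e(W)$ generates an invariant ideal, because two Thom classes differ by a unit.
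\item[(B4)] Let $v_i$ be the coefficient of $t^{p^i}$ in the $p$-series $[p](t)$, and $I_j=(v_0,\dots,v_{j-1})$. Every $MU_*MU$-comodule is a filtered colimit of finitely presented ones~\cite{MR}. Each of these has a finite filtration whose quotients are shifts of modules $MU_*/I_j$ with $0\leq j<\infty$~\cite{Landweber}.
\end{itemize}

\begin{lemma}\label{kill}
Let $(F,F')$ be a finite $T$-CW pair and $\mathcal X$ a set of characters. Suppose that each stabiliser of $F\setminus F'$ lies in the kernel of some member of $\mathcal X$. Then a product of Euler classes of members of $\mathcal X$ annihilates $h_*(F,F')$ and $MU^T_*(F,F')$.
\end{lemma}

\begin{proof}
If $\chi\in H^\perp$, then $e(\chi)$ acts as zero on the homology of $T/H$. Take one such factor for each cell.
\end{proof}

\section{Isolating the divisible part}\label{divisible}

Put $S=S_{T[p]}$. Each element of $h_*(F)$ is annihilated by some element of $S$, so localising at $S$ gives no information. We therefore form a countable product first, and set
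\[
\HH(F)=S^{-1}\prod_{\mathbb N}h_*(F),\qquad \HH=\HH(\mathrm{pt}).
\]
Here $h_*(F)$ is regarded as an ungraded module. The functor $\HH(-)$ has long exact sequences and Thom isomorphisms. A statement about $\HH(F)$ amounts to a statement about $h_*(F)$ which is uniform over all degrees.

A sequence acts \emph{regularly} on a module if each term acts injectively modulo the previous ones. The factorisation of the $p$-series in the next proof comes from Drinfeld's level structures~\cite{Drinfeld}.

\begin{lemma}\label{regular}
Let $T[p]\leq H\leq T[q]$, and let $\psi_1,\dots,\psi_r$ be a basis of $H^\perp$. For every $j\geq0$, the sequence $v_0,\dots,v_{j-1},e(\psi_1),\dots,e(\psi_r)$ acts regularly on $S_H^{-1}\HH$.
\end{lemma}

\begin{proof}
Write $\oplus$ and $\ominus$ for the operations of the formal group law. We construct series $w_k\in MU_*[[t_1,\dots,t_k]]$, with constant term congruent to $v_{j+k-1}$ modulo $I_{j+k-1}$, such that
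\begin{equation}\label{factor}
[p](t_k)\equiv w_k\prod_a(t_k\ominus t_a)^{p^j}\pmod{I_j,w_1,\dots,w_{k-1}}.
\end{equation}
Here $a$ runs over $\{0,\dots,p-1\}^{k-1}$, and $t_a=[a_1](t_1)\oplus\dots\oplus[a_{k-1}](t_{k-1})$.

Given $w_1,\dots,w_{k-1}$, let $R=MU_*[[t_1,\dots,t_{k-1}]]/(I_j,w_1,\dots,w_{k-1})$. The constant terms of these relations form a regular sequence. So $R$ is complete and separated for the $t$-adic filtration, and its associated graded ring is $(MU_*/I_{j+k-1})[t_1,\dots,t_{k-1}]$. Hence $R$ is a domain in which the $t_a$ are distinct. Moreover $[p](t_a)=0$ in $R$, by the earlier instances of~\eqref{factor}.

It follows that $[p](t_k)=[p](t_k\ominus t_a)$ is divisible in $R[[t_k]]$ by $(t_k\ominus t_a)^{p^j}$. The elements $t_k\ominus t_a$ are unit multiples of the pairwise non-associate primes $t_k-t_a$. So the product in~\eqref{factor} divides $[p](t_k)$, and we let $w_k$ be a lift of the quotient. Setting $t_1=\dots=t_{k-1}=0$ gives $[p](t_k)\equiv w_k\,t_k^{p^{j+k-1}}$ modulo $I_{j+k-1}$. This identifies the constant term and completes the construction.

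As $H\geq T[p]$, we can write $\psi_i=\theta_i^{\,p}$. Substitute $t_i=e(\theta_i)$. Then $[p](t_k)$ becomes $e(\psi_k)$, and each $t_k\ominus t_a$ becomes the Euler class of a character outside $H^\perp$.

The skeletal filtration of $E$ has quotients which are free over $MU_*$ and on which the $t_i$ act as zero. The sequence $v_0,\dots,v_{j-1},w_1,\dots,w_r$ acts regularly on these quotients. Hence it acts regularly on $E$, on $\prod_{\mathbb N}E$, and on $S_H^{-1}\HH$. On the last module, \eqref{factor} shows that $e(\psi_k)$ is a unit multiple of $w_k$ modulo the previous terms.
\end{proof}

Let $J\subset L$ be the ideal generated by the Euler classes of a basis of $T[q]^\perp$. The next lemma is a version of Landweber's exact functor theorem. Its proof uses the stratification by subgroups which Hausmann and Meier study in~\cite{HM}.

\begin{lemma}\label{flat}
If $N$ is an $MU^T_*MU$-comodule annihilated by a power of $J$, then $\Tor_i^L(N,\HH)=0$ for all $i>0$.
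\end{lemma}

\begin{proof}
Call a module \emph{acyclic} if it has this vanishing property. Acyclic modules are closed under extensions, filtered colimits and kernels of surjections. So we may assume $JN=0$. By (B1), the action of $e(\chi)$ on $N$ then depends only on the class of $\chi$ modulo $T[q]^\perp$. We argue by induction on the number of classes for which this action is neither zero nor invertible.

Suppose that $z=e(\chi)$ belongs to such a class. By (B3), we have an exact sequence of comodules
\[
0\to N'\to N\to N[1/z]\to N''\to0 .
\]
Both $N'$ and $N''$ are exhausted by the kernels of the powers of $z$, whose successive quotients are annihilated by $z$. Any Euler class which is zero or invertible on $N$ remains so on these quotients and on $N[1/z]$. By induction, $N'$, $N''$ and $N[1/z]$ are acyclic, and hence so is $N$.

It remains to treat the case where each $e(\chi)$ is zero or invertible on $N\neq0$. By (B1), the characters of the first kind form a group, which is $H^\perp$ for some $H\leq T[q]$. If $H\not\geq T[p]$, then an element of $S$ annihilates $N$, so all the Tor groups vanish.

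Assume therefore that $H\geq T[p]$. Now $N$ is a comodule over the Hopf algebroid formed by $\Phi_H$ and $\pi_*(\Phi^HMU\wedge\Phi^HMU)$. By (B2), $\Phi^HMU$ is a free $MU$-module, so the latter ring is
\[
\Phi_H\otimes_{MU_*}MU_*MU\otimes_{MU_*}\Phi_H .
\]
Faithfully flat descent~\cite{Hovey} gives $N\cong\Phi_H\otimes_{MU_*}N_0$ for some $MU_*MU$-comodule $N_0$. By (B4), it suffices to consider $N=\Phi_H/I_j\Phi_H$. By (B1) and (B2), the Koszul complex over $S_H^{-1}L$ on the sequence of Lemma~\ref{regular} is a flat resolution of this module. By that lemma, its tensor product with $\HH$ is exact in positive degrees.
\end{proof}

\begin{proposition}\label{uniform}
For every $q$-complex $F$, there are $y_1,\dots,y_s\in MU^T_*(F)$ and $e\in S$ such that
\[
e\,h_*(F)=y_1E+\dots+y_sE .
\]
Every element of $S$ acts surjectively on this submodule.
\end{proposition}

\begin{proof}
We first show that the product map $\mu\colon MU^T_*(F)\otimes_L\HH\to\HH(F)$ is bijective. By Lemma~\ref{kill}, the groups $MU^T_*(F,F')$ of a pair of $q$-complexes are annihilated by a power of $J$. So Lemma~\ref{flat} shows that the source of $\mu$ has long exact sequences. By the five lemma, we may assume that $F=T/H$.

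Let $\psi_1,\dots,\psi_r$ be a basis of $H^\perp$, so that $T/H=\prod S(\psi_i)$. Smash together the cofibre sequences $S(\psi_i)_+\to S^0\to S^{\psi_i}$. This gives finite spectral sequences converging to $MU^T_*(F)$ and to $\HH(F)$. They start from the Koszul complexes of the $e(\psi_i)$ on $L$ and on $\HH$ respectively. The first Koszul complex is a resolution by (B1). The second is a resolution by Lemma~\ref{flat}, applied to $L/(e(\psi_1),\dots,e(\psi_r))$. Thus $\mu$ is identified with the identity of $\HH/(e(\psi_1),\dots,e(\psi_r))\HH$.

The group $h_*(F)$ is countable. Enumerate it as a sequence $(c_\nu)$, and view this sequence as an element of $\HH(F)$. It lies in the image of $\mu$. After clearing denominators, we obtain one element $e\in S$ and finitely many $y_i$ such that $ec_\nu\in\sum y_iE$ for all $\nu$.

A character which is non-trivial on $T[p]$ is a power, with exponent prime to $p$, of a member of some basis of the character group. Its Euler class is therefore a unit times a power series generator of $MU^*(BT)$, and acts surjectively on $E$. This proves the last assertion. It also gives the reverse inclusion $\sum y_iE=e\sum y_iE\subset e\,h_*(F)$.
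\end{proof}

\section{Symmetrisation of bordism classes}\label{sym}

\begin{df}
A closed stably complex manifold $Z$ is \emph{symmetric} if it has a smooth action of $\SU$ such that
\begin{itemize}
\item the fixed set has codimension at least $4$ everywhere, and
\item the line bundle $(\det TZ)^{\otimes q}$ admits an equivariant structure for which every stabiliser acts trivially on the corresponding fibre.
\end{itemize}
Let $\Sym_*(X)\subset MU_*(X)$ be the $\Z_{(p)}$-span of all maps from symmetric manifolds to $X$.
\end{df}

This is an $MU_*$-submodule, and it is natural in $X$. The second condition will allow us to pass to spin manifolds. Fix a basis $\chi_1,\dots,\chi_r$ of the character group of $T$, where $r\geq1$, and put $x_j=e(\chi_j)$.

\begin{proposition}\label{symmetrise}
Let $F$ be a $q$-complex and $y\in MU^T_*(F)$. There is an integer $m$ such that
\[
yE\subset\Sym_*(F_{hT})+\ker\,(x_1\cdots x_r)^m .
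\]
\end{proposition}

\begin{proof}
We may assume that $y$ is homogeneous and comes from the unlocalised group.

\emph{Step 1: a geometric description of the product.}
A \emph{chart} $(N,f)$ consists of
\begin{itemize}
\item a smooth $T$-manifold $N$ without boundary, with an equivariant map to $F$, whose tangent bundle is given stably as a difference of complex $T$-bundles;
\item a smooth equivariant map $f\colon N\to W$ to a unitary representation, with compact zero set.
\end{itemize}
After shrinking $N$, the preimage of a small closed ball around $0$ is compact. All stabilisers of $N$ lie in $T[q]$.

A chart induces a map $E\to h_*(F)$ as follows. Represent a class of $E$ by $\Sigma/T$, where $\Sigma$ is a closed free $T$-manifold. As $T$ acts freely on $N\times\Sigma$, we can perturb $f$ equivariantly on this product so that it becomes transverse to $0$. Then take the quotient of its zero set by $T$. The resulting class is unchanged by homotopies of $f$ with compact total zero set.

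Multiplication by $y$ is induced by a chart. Indeed, represent $y$ by an equivariant map $S^U\to\operatorname{Th}(\gamma)\wedge F_+$, where $\gamma$ is the tautological bundle over a Grassmannian of some representation~$W$. Let $N_0\subset U$ be the preimage of the complement of the base point, and smooth the map from $N_0$ to the total space of $\gamma$. Let $N$ be the total space of the pullback of $\gamma^\perp$ to $N_0$. Let $f$ be the sum of the coordinates in $\gamma$ and in $\gamma^\perp$. The procedure above is then the Pontryagin--Thom description of the product.

\emph{Step 2: reduction to the characters $\chi_j^{\pm1}$.}
We modify the chart without changing the image of $E$. Trivial summands of $W$ are removed by taking the preimage of a small regular value. Define the length of the character $\prod\chi_j^{a_j}$ to be $\sum|a_j|$. Suppose that $W=\psi\oplus W'$, where $\psi$ has length at least $2$, and write $f=(f_\psi,f')$. Choose shorter characters $\chi$, $\chi'$ with $\psi=\chi\chi'^{-1}$.

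Let $\beta\colon B\to\chi\oplus\chi'$ be the blow-up of the origin. The manifold $B$ fibres over the projective line of $\chi\oplus\chi'$, so the formula
\[
\eta([u:v])=\frac{2u\bar v}{|u|^2+|v|^2}
\]
defines an equivariant map $\eta\colon B\to\psi$. On the projective line, $\eta$ is the orthogonal projection of the sphere onto the unit disc. So $\eta$ is a submersion where $|\eta|<1$. Where $|\eta|=1$, its differential maps onto the tangent line of the unit circle.

The pair $(B,\beta)$ is a chart over a point, and $\beta$ is proper of degree one. Hence it acts on $E$ by an element of $MU^0(BT)$ with constant term $1$, which is a unit. Therefore $(N\times B,(f,\beta))$ has the same image as $(N,f)$.

Choose a small $\varepsilon>0$ such that $\varepsilon^2$ is a regular value of $|f_\psi|^2$. Deform $f_\psi$ linearly into $f_\psi-\varepsilon\eta$. By the description of $d\eta$, the latter map is transverse to $0$. Its zero set, with the map $(f',\beta)$, is a chart with the same image and with target $W'\oplus\chi\oplus\chi'$. After finitely many such moves, only the characters $\chi_j^{\pm1}$ occur in the target.

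\emph{Step 3: the action of $\SU$.}
For positive integers $k=(k_1,\dots,k_r)$, let
\[
\Sigma_k=\prod_jS\bigl(k_j(\chi_j\oplus\chi_j^{-1})\bigr).
\]
The quotient $\Sigma_k/T$ is $\prod\C P^{2k_j-1}$, with a stable complex structure of trivial determinant. The classes $x^\delta[\Sigma_k/T]$ for $\delta\in\{0,1\}^r$ reduce to a basis of $H_*(BT)$, so they generate $E$ over $MU_*$.

The factor $x^\delta$ can be absorbed in the chart, by adding characters $\chi_j$ to the target with the zero map. We can also replace $(N,f)$ by $(N\times U,f\times\mathrm{id})$ for any unitary representation $U$. So it suffices to consider the products of the $\Sigma_k$ with finitely many charts $(N,f)$, all with target
\[
\textstyle\bigoplus_jV_j,\qquad V_j=l(\chi_j\oplus\chi_j^{-1}),
\]
for a single integer $l$. If $k_j\leq l+1$ for some $j$, then the product is annihilated by $x_j^m$, where $m=2l+2$.

Assume now that $k_j\geq l+2$ for all $j$. Let $\pi_j$ be a coordinate projection from the $j$-th sphere to $V_j$, and put
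\[
\widetilde Z=\{(n,v)\in N\times\Sigma_k\mid f_j(n)=\varepsilon_j\pi_j(v_j)\text{ for all }j\}.
\]
By Sard's theorem, we can choose small $\varepsilon_j>0$ such that, for every set $I$ of indices, $(\varepsilon_j^2)_{j\in I}$ is a regular value of $(|f_j|^2)_{j\in I}$. The map $\pi_j$ is a submersion over the open unit ball. Over the unit sphere, its differential maps onto the tangent space of that sphere. So the equations are transverse, and $Z=\widetilde Z/T$ is a closed manifold representing the product.

Let $\SU$ act in the standard way on a summand $\chi_1\oplus\chi_1$ of $\ker\pi_1$, and trivially on all other coordinates and on $N$. This action commutes with $T$, and the defining equations are invariant. So the fixed set in $\widetilde Z$ has normal representation $\C^2$. As every homomorphism $\SU\to T$ is trivial, the fixed set in $Z$ is the image of that in $\widetilde Z$. It therefore has codimension $4$.

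Finally, $\det TZ$ is obtained by descent from the pullback of $\det TN$, on which we let $\SU$ act trivially. If $(t,g)\in T\times\SU$ fixes $(n,v)$, then $t$ fixes $n$. Hence $t^q=1$, and $(t,g)$ acts trivially on the fibre of $(\det TN)^{\otimes q}$. So $Z$ is symmetric.
\end{proof}

\section{Reduction of the stabilisers}\label{reduction}

We now remove the elementary abelian subgroups one at a time, in the manner of Quillen~\cite{Quillen} and Duflot~\cite{Duflot} for cohomology modulo $p$.

\begin{proposition}\label{core}
For every torus $T$ and every $q$-complex $F$, there is a map $K\to F_{hT}$ from a finite complex such that $h_*(F)$ is the sum of $\Sym_*(F_{hT})$ and the image of $MU_*(K)$.
\end{proposition}

\begin{proof}
We use induction on the number of subgroups $A\leq T[p]$ with $F^A\neq\emptyset$. If $T$ acts freely, take $K=F/T$. Otherwise, let $A\neq1$ be a maximal such subgroup. It suffices to find a representation $W$ with $W^A=0$ and
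\begin{equation}\label{goal}
h_*(F)=\Sym_*(F_{hT})+\ker e(W).
\end{equation}
Indeed, $\ker e(W)$ is the image of $h_*(F\times S(W))$, and the induction hypothesis applies to $F\times S(W)$. All the representations $W_i$ below satisfy $W_i^A=0$.

Choose a subtorus $T'$ with $T[p]=A\times T'[p]$, and put $\bar T=T/T'$. Then $A$ maps isomorphically onto $\bar T[p]$. By maximality, every stabiliser $H$ of $F^A$ satisfies $H\cap T[p]=A$. So $T'$ acts freely on $F^A$. The quotient $F^A/T'$ is a $q$-complex for $\bar T$, with the same Borel construction as $F^A$.

Apply Propositions~\ref{uniform} and~\ref{symmetrise} to this quotient. They give representations $W_1$ and $W_2$ of $\bar T$ such that the module $\mathcal D=e(W_1)h_*(F^A)$ satisfies
\begin{equation}\label{D}
\mathcal D\subset\Sym_*((F^A)_{hT})+\ker e(W_2).
\end{equation}
Moreover, $e(V)\mathcal D=\mathcal D$ for every representation $V$ of $\bar T$ with $V^A=0$.

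By Lemma~\ref{kill}, there is a representation $W_0$ of $T$ such that $e(W_0)$ annihilates $h_*(F,F^A)$. We claim that $e(W_0)\mathcal D=\mathcal D$. A stabiliser of $F^A\times S(W_0)$ meets $T[p]$ in a proper subgroup of $A$. So it maps isomorphically onto a subgroup of $\bar T$ which does not contain $\bar T[p]$. By Lemma~\ref{kill}, $h_*(F^A\times S(W_0))$ is then annihilated by $e(W_3)$ for some representation $W_3$ of $\bar T$. The Gysin sequence gives $e(W_3)h_*(F^A)\subset e(W_0)h_*(F^A)$. Multiplying by $e(W_1)$, we get $\mathcal D=e(W_3)\mathcal D\subset e(W_0)\mathcal D$, which proves the claim.

Now let $c\in h_*(F)$. The class $e(W_0)c$ comes from $h_*(F^A)$. Hence $e(W_0)e(W_1)c$ comes from $\mathcal D=e(W_0)e(W_1)\mathcal D$. So $c$ differs from the image of an element of $\mathcal D$ by an element of $\ker e(W_0\oplus W_1)$. Together with~\eqref{D}, this proves~\eqref{goal} for $W=W_0\oplus W_1\oplus W_2$.
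\end{proof}

\begin{proof}[Proof of Theorem~\ref{symmetry}]
We may assume that $X$ has finite skeleta. It suffices to show that one skeleton has the required properties after localisation at each prime $p$ concerned.

Suppose first that $p$ divides the order of no stabiliser. Then $X\to Y/G$ is a stable $p$-local equivalence. Its inverse factors through the skeleton of $X$ of dimension $\dim Y$. So this skeleton carries all $p$-local bordism classes.

Finitely many primes remain. For such a prime, let $P\leq G$ be a Sylow $p$-subgroup, and put $q=|P|$. Embed $P$ in $U(d)$, let $T$ be a maximal torus, and let $F=U(d)\times_PY$. This is a $q$-complex, since it is built from finitely many discs times compact smooth $T$-manifolds $U(d)/P_\sigma$. Consider the maps
\[
F_{hT}\longrightarrow Y_{hP}\longrightarrow X .
\]
The first is the flag bundle of a complex vector bundle, so it is surjective on $MU_*$. The second is a covering of degree prime to $p$, so by transfer it is surjective on $p$-local $MU_*$. Part (1) now follows from Proposition~\ref{core}.

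For part (2), let $p$ be odd. Given a stably complex manifold $Z\to X$, let $\varphi(Z)$ be the zero set of a transverse section of
\[
(\det TZ)^{\otimes q}\boxtimes\mathcal O(2)\quad\text{over}\quad Z\times\C P^1 .
\]
Its determinant line bundle is $(\det TZ)^{\otimes(1-q)}$. This has a preferred square root, as $q$ is odd. We thus get a natural homomorphism $\varphi\colon MU_n(X)\to\spin_n(X)$. On $SU$-manifolds, $\varphi$ is twice the forgetful map. The composite $MSp\to MSU\to MSpin$ is an equivalence away from $2$, so $\varphi$ is surjective at $p$.

Let $Z$ be symmetric, and let $\SU$ act trivially on $\C P^1$. The stabilisers act trivially on the fibres of our line bundle. So by the slice theorem, finitely many invariant sections generate it everywhere. A generic linear combination of them is transverse, and its zero set $\varphi(Z)$ is invariant. This zero set has codimension $2$ in $Z\times\C P^1$, while the fixed set has codimension at least $4$. Hence $\SU$ acts non-trivially on every component of $\varphi(Z)$. Applying $\varphi$ to the decomposition obtained from Proposition~\ref{core} proves part (2).
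\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a torsion-free normal subgroup $\Gamma'$ of finite index. With $G=\Gamma/\Gamma'$ and $Y=\Gamma'\backslash\EG$, we have $Y_{hG}\simeq B\Gamma$. Let $K$ be given by Theorem~\ref{symmetry}.

Consider the $ko_*$-module
\[
O_*=D\bigl(\spin_*(B\Gamma)\bigr)\big/ko_*^+(B\Gamma).
\]
Suppose that $\Gamma$ has no $2$-torsion. By Theorem~\ref{symmetry} and (P3), $O_*$ is a subquotient of $ko_*(K)$. The ring $ko_*$ is Noetherian, so the kernel of $\alpha$ on $O_*$ is finitely generated.

As $\Gamma$ is finitely presented, every spin bordism class of dimension at least $5$ is represented by a connected manifold with fundamental group $\Gamma$. So if the assembly map is injective, (P2) shows that each generator of this kernel is annihilated by a power of $b$. The kernel is then a finitely generated module over some $ko_*/(b^k)$, and vanishes in large degrees. With (P1), this proves (1). The same argument applied to $O_*[1/2]$ proves (2).

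For (3), let $n>\max(4,\dim K,\dim Y)$. Classes which come from $K$ vanish in $H_n(B\Gamma;\Z)$. By Theorem~\ref{symmetry} and (P3), every stably complex $n$-manifold over $B\Gamma$ therefore has its homology class in $H_n^+(B\Gamma)$. If $\Gamma$ has no $2$-torsion, the same holds for spin manifolds, and $H_n(B\Gamma;\Z)$ is finite of odd order. Spin and oriented bordism agree after inverting $2$, so it then holds for all oriented manifolds. We conclude by (P1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{odd}]
As $|G|$ is odd, the manifold $M$ is orientable, and it is spin if and only if its universal cover $\widetilde M$ is. The non-spin case follows from Theorem~\ref{main}(3).

Suppose that $M$ is spin and that $\widetilde M$ admits positive scalar curvature. The reduced group $\widetilde{ko}_n(BG)$ has odd order, while $KO_n(\R G)$ has no odd torsion. So $\alpha(M)$ is determined by the ordinary index of $M$ in $KO_n$. The product of this index with $|G|$ is the index of $\widetilde M$, which vanishes. Hence $\alpha(M)=0$, and Theorem~\ref{main}(1) applies.
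\end{proof}

\section{The Bianchi groups}\label{Bianchi}

Let $\Gamma$ have finite index in a Bianchi group. We use the cocompact $2$-dimensional model $X$ for $\EG$ due to Harder and Mendoza, subdivided as in~\cite{Rahm}. Its $2$-cells have trivial stabilisers, and its edges have stabilisers of order at most $3$. By Klein's classification, also recalled in~\cite{Rahm}, the only other vertex stabilisers are $(\Z/2)^2$, $S_3$ and $A_4$.

As above, put $G=\Gamma/\Gamma'$ and $Y=\Gamma'\backslash X$. Let $Q$ be the cofibre of the map of $G$-spectra $EG_+\wedge ko\to KO_G$. It fits into an exact sequence
\[
Q_{n+1}(Y)\xrightarrow{\ \delta\ }ko_n(B\Gamma)\longrightarrow KO_n^G(Y)=KO_n^\Gamma(X).
\]
Write $Q_m[H]=Q_m(G/H)$. We have $Q_m[1]=0$ for $m\geq0$. We need two facts about the stabilisers.

\begin{itemize}
\item[(F1)] For each stabiliser $H$ and each $m\geq5$, the kernel of $\alpha$ on $ko_m(BH)$ equals $ko_m^+(BH)$. This is proved in~\cite{Stolz92,BGS} for the cyclic groups and $S_3$, and in~\cite{Malhotra} for $(\Z/2)^2$. For $A_4$, it follows by transfer to the Sylow subgroups~\cite{KS}.
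\item[(F2)] If $C$ has order $2$ or $3$ and $m\geq1$, then $Q_m[C]$ is torsion-free, and it vanishes for odd $m$.
\end{itemize}

To check (F2), recall from~\cite{BG} that $ko_*(BC)\to KO_*(BC)$ is injective, and that in positive degrees the two groups have the same image in $KO_*(\R C)$. So $Q_m[C]$ embeds in the corresponding group for periodic $K$-theory. The latter is $\pi_m\Phi^CKO$. It equals $KO_m[1/2]$ if $|C|=2$, and $KU_m[1/3]$ if $|C|=3$.

\begin{proof}[Proof of Theorem~\ref{bianchi}]
The assembly map is injective~\cite{Kasparov}. By (P1), it suffices to show that $\delta$ takes values in $ko_n^+(B\Gamma)$ for $n\geq5$. We may check this after localising at each prime $p$.

The $2$-cells are free, so every class of $Q_{n+1}(Y)$ comes from a class $\xi$ on the $1$-skeleton $Y^1$. There is an exact sequence
\[
\bigoplus_vQ_{n+1}[\Gamma_v]\to Q_{n+1}(Y^1)\xrightarrow{\ \partial\ }\bigoplus_eQ_n[\Gamma_e]\xrightarrow{\ \Psi\ }\bigoplus_vQ_n[\Gamma_v],
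\]
where the sums run over the orbits of vertices and of edges. By (F1), $\delta$ sends the image of the first map into $ko_n^+$. So it suffices to find $\xi'$ with $\partial\xi'=\partial\xi$ and $\delta\xi'\in ko_n^+$. By (F2), we may assume that $n$ is even, so that $n\geq6$.

Write $\partial\xi=\sum_Cb_C$. Here $C$ runs over representatives of the conjugacy classes of subgroups of prime order, and $b_C$ is supported on the edges whose stabiliser is conjugate to $C$. Let $N$ be the normaliser and $Z$ the centraliser of $C$ in $\Gamma$.

We may assume that $[N:Z]$ is invertible whenever $b_C\neq0$. This is automatic unless $p=2$ and $|C|=3$. For $p=2$, multiply $\xi$ by Dress's idempotent~\cite{Dress} of the $2$-local Burnside ring of $G$, whose marks are $1$ on the $2$-subgroups and $0$ on all others. It acts as the identity on $ko_n(B\Gamma)_{(2)}$, so $\delta\xi$ is unchanged. Its restriction to a group $C$ of order $3$ is $\frac13[C/1]$, so its action on $Q_n[C]$ factors through $Q_n[1]=0$.

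We now split $\Psi$ rationally, as in the representation ring splitting of~\cite{Rahm}. Characters identify $Q_n[H]\otimes\C$ with the space of class functions $u$ on $H\setminus\{1\}$ which satisfy $u(g^{-1})=(-1)^{n/2}u(g)$. The map $\Psi$ is given by induction. Every non-trivial element of a stabiliser has prime order, so we can sort these elements by the conjugacy class of the subgroup they generate. This splits $\Psi\otimes\Q$ into the boundary maps of the complexes
\[
C_*(X^C)\otimes_NQ_n[C]\otimes\Q ,
\]
where $C_*$ denotes cellular chains. Each $b_C$ is thus rationally a cycle of the corresponding complex.

The transfer of $b_C$ from $N$ to $Z$ lies in $C_1(Z\backslash X^C)\otimes Q_n[C]$. It is rationally a cycle, and by (F2) it is a cycle. Its push-forward to $N$ is $[N:Z]\,b_C$. Therefore $b_C$ is a sum of images of elements $\lambda\otimes u$, where $\lambda$ is a simple loop in the graph $Z\backslash X^C$ and $u\in Q_n[C]$.

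Such a loop lifts to an edge path from a vertex $x$ to $zx$, where $z\in Z$ has infinite order. The translates of this path define a map $\R\to X^1$ which is equivariant for $\Lambda=\langle z\rangle\times C$. The element $z$ acts trivially on the characters of $C$, and hence on $Q_n[C]$ by (F2). So $u$ defines a class in $Q_{n+1}(\Gamma'\backslash(\Gamma\times_\Lambda\R))$. The image of this class in $Q_{n+1}(Y^1)$ has boundary $\lambda\otimes u$. Its image under $\delta$ comes from the kernel of $\alpha$ on
\[
ko_n(B\Lambda)=ko_n(BC)\ \oplus\ [S^1]\times ko_{n-1}(BC).
\]
The map $\alpha$ respects this splitting, so by (F1) its kernel lies in $ko_n^+(B\Lambda)$. The sum of these classes is the required $\xi'$.
\end{proof}

\end{document}
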